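# Finite-dimensional motives, the standard conjectures, and exceptional Hodge classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kimura–O'Sullivan finite-dimensionality conjecture implies Grothendieck's standard conjectures over $\mathbb C$. It therefore implies the variational Hodge conjecture and the Hodge conjecture for all abelian varieties. It suffices to assume the sign conjecture together with finite-dimensionality for smooth hypersurfaces. We also prove, unconditionally, that the connected monodromy field of every abelian variety over a number field is computable.

## 1. Introduction

Gallese, Goodson and Lombardo [GGL] determine the exceptional Hodge classes on powers of the Jacobian of $y^2=x^m+1$, and compute their field of definition. Two questions about an arbitrary abelian variety $A$ lie behind their work.

1. Are the exceptional Hodge classes on $A$ algebraic?
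2. When $A$ is defined over a number field $K$, can one compute the connected monodromy field $K(\varepsilon_A)$? They point out that no general algorithm is known.

We reduce the first question to a finiteness conjecture, and answer the second.

Unless stated otherwise, varieties are smooth and projective over $\mathbb C$, and coefficients are rational. A map between cohomology groups is *algebraic* if an algebraic correspondence induces it. For $X$ of dimension $n$ with hyperplane class $L$, the Lefschetz standard conjecture $B(X)$ says that the inverse of
$$L^{n-i}:H^i(X)\longrightarrow H^{2n-i}(X)$$
is algebraic for every $i<n$.

A *tensor category* will mean an additive, $\mathbb Q$-linear, rigid symmetric monoidal category with $\operatorname{End}(\mathbf 1)=\mathbb Q$. Tensor functors are $\mathbb Q$-linear and symmetric monoidal. An object $M$ is *even* if the antisymmetrizer vanishes on some $M^{\otimes N}$, and *odd* if the symmetrizer does. It is *finite-dimensional* if it is a finite direct sum of even and odd objects. The **Kimura–O'Sullivan conjecture** says that every Chow motive is finite-dimensional [Ki].

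### Previous results

The Hodge conjecture for abelian varieties is known in special cases, notably by work of Shioda, Aoki and Schoen, and in dimension at most five by work of Markman (2025). I also recall announcements by OpenAI in 2026 covering CM abelian varieties and some further families. I cannot verify these here and do not use them.

Following Abdulali, André [An] proved that conjecture $B$ for all varieties implies the Hodge conjecture for all abelian varieties. Conjecture $B$ is known to follow from Voevodsky's smash-nilpotence conjecture, and from the existence of a motivic $t$-structure (Beilinson [Be]). Both hypotheses imply finite-dimensionality.

Ayoub [Ay3] showed that Schur-finiteness for hypersurfaces implies Schur-finiteness for all motives. To my knowledge, finite-dimensionality was not known to imply $B$. The two are usually assumed separately.

For the second question, [GGL] treats Fermat Jacobians, and Zywina [Zy] gives a heuristic method.

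### New results

For a smooth hypersurface $V\subset\mathbb P^{d+1}$, powers of the hyperplane class give a decomposition of Chow motives
$$h(V)=\bigoplus_{j=0}^d\mathbb L^j\oplus h_{\rm prim}(V),$$
where $\mathbb L$ is the Lefschetz motive. Consider the following statements.

- **$(S_n)$** For every $X$ of dimension at most $n$, the projector $H^*(X)\to H^{\rm even}(X)$ is algebraic. This is the sign conjecture.
- **$(H_n)$** For every smooth hypersurface $V$ of dimension $1\le d\le n$, the Chow motive $h_{\rm prim}(V)$ is even if $d$ is even, and odd if $d$ is odd.

Fermat hypersurfaces satisfy the condition in $(H_n)$, by the Shioda–Katsura inductive structure used in [GGL].

**Theorem A.** *The statements $(S_n)$ and $(H_n)$ together imply $B(X)$ for every $X$ of dimension at most $n$.*

**Corollary B.** *The Kimura–O'Sullivan conjecture over $\mathbb C$ implies:*

1. *all the standard conjectures over $\mathbb C$, including equality of homological and numerical equivalence;*
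2. *Grothendieck's variational Hodge conjecture;*
3. *the Hodge conjecture for every complex abelian variety;*
4. *conservativity of the Betti realization on Voevodsky's category $DM_{\rm gm}(\mathbb C)$.*

*Murre's conjectures, equivalently the Bloch–Beilinson filtration conjecture of [Ja2], also imply (1)–(3).*

**Theorem C.** *There is an algorithm which, given any abelian variety $A$ over a number field $K$, computes $K(\varepsilon_A)$ and the rank of the $\ell$-adic monodromy group. Its correctness and termination are unconditional.*

Theorem A is the main result. Its hypotheses remain open, so I do not claim an unconditional proof of the Hodge conjecture for abelian varieties.

The new ingredient is Proposition 2: a complex of motives that is finite-dimensional *as a complex* must split. We apply this to limits of hypersurfaces, and the splitting supplies the required algebraic cycles. The idea of degenerating hypersurfaces comes from [Ay3]. Minimal weight complexes and numerical weight complexes appear in work of Wildeshaus and Bondarko.

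## 2. Finite-dimensional complexes split

Write $\chi(M)=\operatorname{tr}(\mathrm{id}_M)$ for the categorical dimension. The following lemma is essentially Kimura's.

**Lemma 1.** *In a tensor category, let $C=E\oplus O$, where $E$ is a sum of even objects and $O$ is a sum of odd objects. Then*
$$\kappa(C):=\chi(E)-\chi(O)$$
*is independent of the decomposition and is preserved by tensor functors.*

*Proof.* Let $f:P\to Q$, where the antisymmetrizer kills $P^{\otimes a}$ and the symmetrizer kills $Q^{\otimes b}$. Every partition $\lambda$ of $N=ab$ has at least $a$ rows or at least $b$ columns. By the branching rule, the central idempotent $e_\lambda\in\mathbb Q[S_N]$ kills $P^{\otimes N}$ or $Q^{\otimes N}$. Hence
$$f^{\otimes N}=\sum_\lambda e_\lambda f^{\otimes N}e_\lambda=0.$$
For any $g:Q\to P$, it follows that $\operatorname{tr}(gf)^N=\operatorname{tr}((gf)^{\otimes N})=0$.

Now let $C=E'\oplus O'$ be another decomposition, and let $p,p'$ be the projectors onto $E,E'$. The preceding paragraph gives
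$$\operatorname{tr}(p(1-p'))=\operatorname{tr}(p'(1-p))=0.$$
Thus $\chi(E)=\chi(E')$, and so $\chi(O)=\chi(O')$. Finally, tensor functors preserve parity and traces. ∎

For a super vector space, $\kappa$ is the total dimension.

Let $\mathcal M_{\rm hom}$ and $\mathcal M_{\rm num}$ be the categories of homological and numerical motives, with their natural, unmodified symmetry. Betti cohomology is a faithful tensor functor $H$ from $\mathcal M_{\rm hom}$ to super vector spaces. A morphism $d:P\to Q$ becomes zero in $\mathcal M_{\rm num}$ exactly when $\operatorname{tr}(gd)=0$ for all $g:Q\to P$.

Call $P\in\mathcal M_{\rm hom}$ *signed* if $P=P_+\oplus P_-$, with $H(P_+)$ purely even and $H(P_-)$ purely odd. By faithfulness, $P$ is then finite-dimensional, and $\kappa(P)=\dim H(P)$. The projector onto $P_+$ is central, so summands of signed motives are signed.

Bounded homotopy categories $K^b$ of tensor categories are tensor categories, with the Koszul sign rule. A shift by one exchanges even and odd objects and preserves $\kappa$.

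**Proposition 2.** *Let $C$ be a bounded complex of signed homological motives. Suppose that $C$ is finite-dimensional in $K^b(\mathcal M_{\rm hom})$. Then $C$ is isomorphic, as a complex, to the direct sum of a complex with zero differentials and finitely many two-term complexes $[R\xrightarrow{\rm id}R]$.*

*Proof.* Suppose that a differential $d:C^j\to C^{j+1}$ is not numerically trivial. Choose $g$ with $\operatorname{tr}(gd)\ne0$. Then $u=gd$ is a non-nilpotent element of the finite-dimensional algebra $\operatorname{End}(C^j)$. There is therefore $v\in\mathbb Q[u]$ such that $e=vu$ is a nonzero idempotent.

Let $R$ be the image of $e$, with inclusion $\iota$ and projection $\pi$. Put $a=\pi vg$, so that $ad\iota=\mathrm{id}_R$. The chain maps
$$[R\xrightarrow{\rm id}R]\xrightarrow{(\iota,\,d\iota)}C\xrightarrow{(ad,\,a)}[R\xrightarrow{\rm id}R]$$
exhibit a direct summand of $C$ in degrees $j,j+1$.

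Removing this summand decreases $\sum_j\dim H(C^j)$. After finitely many steps we obtain a complex $C'$ of signed motives, homotopy equivalent to $C$, whose differentials are numerically trivial. We compute $\kappa(C')$ in two ways.

The image of $C'$ in $K^b(\mathcal M_{\rm num})$ is $\bigoplus_j C'^j[-j]$. Lemma 1 gives
$$\kappa(C')=\sum_j\dim H(C'^j).\tag{1}$$

On the other hand, apply $H$, take the cohomology $\mathcal H^j$ of the resulting complex, shift its parity by $j$, and sum over $j$. By the Künneth formula, this is a tensor functor from $K^b(\mathcal M_{\rm hom})$ to super vector spaces. Hence
$$\kappa(C')=\sum_j\dim\mathcal H^j(H(C'))
=\sum_j\dim H(C'^j)-2\sum_j\operatorname{rank}H(d^j).\tag{2}$$

Comparing (1) and (2), every $H(d^j)$ vanishes. Since $H$ is faithful, the differentials of $C'$ are zero. ∎

## 3. The limit of a degeneration

Write $DM(S)=DA^{\text{ét}}(S,\mathbb Q)$, with its six operations, localization triangles and purity isomorphisms. Over a field of characteristic zero, its constructible objects form $DM_{\rm gm}$. Chow motives embed by a tensor functor sending $h(X)$ to $p_*\mathbf 1_X$, where $p$ is the structure map. For any separated scheme $U$ of finite type over $\mathbb C$, put $h_c(U)=p_!\mathbf 1_U$.

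Let $k=\mathbb C((t))$. We call a flat projective morphism $f:\mathcal X\to\operatorname{Spec}\mathbb C[[t]]$ *semistable* if $\mathcal X$ is regular and its special fibre $\mathcal X_0=\bigcup X_i$ is a reduced divisor with simple normal crossings. Let
$$v_i:X_i^\circ=X_i\setminus\bigcup_{j\ne i}X_j\hookrightarrow X_i.$$

We use two published constructions.

**Nearby cycles** (Ayoub [Ay1, §§3.3, 3.5], [Ay2, §10]). There is a triangulated tensor functor
$$\Psi:DM_{\rm gm}(k)\to DM_{\rm gm}(\mathbb C)$$
commuting with Tate twists. For semistable $f$, the nearby-cycle object $\Psi_f\mathbf 1\in DM(\mathcal X_0)$ satisfies
$$\Psi(h(\mathcal X_k))\simeq f_{0*}\Psi_f\mathbf 1,
\qquad
(\Psi_f\mathbf 1)|_{X_i}\simeq v_{i*}\mathbf 1.\tag{3}$$

**Weight complexes** (Bondarko [Bo], with the tensor structure of Aoki [Ao]). There is a conservative triangulated tensor functor
$$w:DM_{\rm gm}(\mathbb C)\to K^b(\mathrm{Chow}(\mathbb C))$$
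which sends a Chow motive to itself in degree zero.

Let $\bar w$ be $w$ followed by passage to homological equivalence. We obtain a tensor functor
$$F=\bar w\circ\Psi:\mathrm{Chow}(k)\longrightarrow K^b(\mathcal M_{\rm hom}),
\qquad F(\mathbb L)=\mathbb L.$$

Let $\mathcal M_{<n}\subset\mathcal M_{\rm hom}$ consist of the summands of finite sums of motives $h(W)\otimes\mathbb L^r$, with $\dim W<n$ and $r\in\mathbb Z$.

**Lemma 3.** *If $f$ is semistable of relative dimension $n$, then $F(h(\mathcal X_k))$ is represented by a bounded complex $C$ with*
$$C^j\in\mathcal M_{<n}\quad(j\ne0),
\qquad
C^0=Q\oplus\bigoplus_i h(X_i),\quad Q\in\mathcal M_{<n}.$$

*Proof.* Call $M\in DM_{\rm gm}(\mathbb C)$ *small* if $\bar w(M)$ is represented by a complex with terms in $\mathcal M_{<n}$. Smallness is preserved by shifts, Tate twists and cones. Localization, resolution of singularities and induction on dimension show that $h_c(W)$ is small for every separated finite-type $W$ of dimension less than $n$.

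Put $U=\coprod_iX_i^\circ$, $\Sigma=\mathcal X_0\setminus U$, and $P=\bigoplus_i h(X_i)$. By (3), $\Psi_f\mathbf 1$ restricts to $\mathbf 1$ on $U$. We have localization triangles
$$h_c(U)\to P\to\bigoplus_i h_c(X_i\setminus X_i^\circ)\xrightarrow{+1},$$
$$h_c(U)\to\Psi(h(\mathcal X_k))\to p_{\Sigma*}\bigl((\Psi_f\mathbf 1)|_\Sigma\bigr)\xrightarrow{+1}.$$

The third term of the first triangle is small.

For the second triangle, purity shows that $v_{i*}\mathbf 1$ is an iterated extension of shifted Tate twists of constant objects supported on the intersections of components lying in $X_i$. By (3), the restriction of $\Psi_f\mathbf 1$ to each normal-crossings stratum is therefore an iterated extension of shifted Tate twists of $\mathbf 1$. All strata in $\Sigma$ have dimension less than $n$. Localization shows that this third term is also small.

Represent the images under $\bar w$ of the two third terms by complexes $D_1,D_2$ with terms in $\mathcal M_{<n}$. Taking two mapping cones represents $F(h(\mathcal X_k))$ by a complex whose underlying graded object is $P\oplus D_1[-1]\oplus D_2$. ∎

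## 4. Proof of Theorem A

We use induction on $n$. Dimensions zero and one are clear. Assume $(S_n)$, $(H_n)$, and conjecture $B$ in dimensions less than $n$. Let $X$ be connected of dimension $n\ge2$.

For $P\in\mathcal M_{\rm hom}$, let $H_{<n}(P)\subset H(P)$ be the sum of the images of all morphisms to $P$ from objects of $\mathcal M_{<n}$. This is an additive subfunctor of $H$. Thus $H^i_{<n}(X)$ is spanned by the images of algebraic maps from the cohomology of varieties of dimension less than $n$.

We first prove
$$H^i(X)=H^i_{<n}(X)\qquad\text{for all }i<n.\tag{4}$$

### Step 1. Degree $n-1$

By generic projection, $X$ is birational to an integral hypersurface $\{G=0\}\subset\mathbb P^{n+1}$. Choose a different, smooth hypersurface $\{G'=0\}$ of the same degree. The family
$$G+tG'=0$$
has smooth generic fibre, and is smooth at the generic point of its special fibre.

Apply semistable reduction [KKMS]: after a finite base change, a projective modification which leaves the generic fibre unchanged makes the family semistable. Rename the new uniformizer $t$, and call the resulting family $\mathcal X$. Its generic fibre $\mathcal X_k$ is a smooth hypersurface.

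The modification is an isomorphism over the generic point of the original special fibre, since the local ring there is a discrete valuation ring. Thus one component, say $X_1$, is birational to $X$.

Write
$$h(\mathcal X_k)=T\oplus M,\qquad T=\bigoplus_{j=0}^n\mathbb L^j,\qquad M=h_{\rm prim}(\mathcal X_k).$$
The field $k$ embeds abstractly in $\mathbb C$, and extension of the ground field is injective on rational Chow groups. Hence $(H_n)$ shows that $M$ is even or odd according to the parity of $n$. The same holds for $F(M)$.

Let $C$ be the complex of Lemma 3. Its terms are signed by $(S_n)$. It is finite-dimensional in the homotopy category, because
$$C\simeq T\oplus F(M).$$
Proposition 2 writes $C$ as the sum of a complex $C'$ with zero differentials and complexes $[R\xrightarrow{\rm id}R]$.

Each such $R$ occurs in two consecutive degrees, at least one of which is nonzero. Lemma 3 therefore gives $R\in\mathcal M_{<n}$. Consequently
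$$C^0\simeq C'^0\oplus R_0,\qquad R_0\in\mathcal M_{<n}.\tag{5}$$

The homotopy equivalence $T\oplus F(M)\simeq C'$ supplies a morphism of motives $\alpha:T\to C'^0$. It also gives an isomorphism of super vector spaces
$$H(T)\oplus\mathcal H^0(H(F(M)))\xrightarrow{\ \sim\ }H(C'^0),$$
whose restriction to $H(T)$ is $H(\alpha)$. Since $F(M)$ has the parity of $n$, the second summand is purely of that parity.

The part of $H(C'^0)$ of parity $n-1$ therefore lies in the image of $H(\alpha)$. As $T\in\mathcal M_{<n}$, it lies in $H_{<n}(C'^0)$. By (5), the part of $H(C^0)$ of parity $n-1$ lies in $H_{<n}(C^0)$. Projecting to the summand $h(X_1)$ gives
$$H^{n-1}(X_1)=H^{n-1}_{<n}(X_1).$$

To pass to $X$, choose a smooth projective $X'$ with birational morphisms $p:X'\to X$ and $q:X'\to X_1$. Let $a\in H^{n-1}(X)$ and put $b=p^*a$. We have just shown that $q^*q_*b\in H_{<n}(X')$.

The difference $b-q^*q_*b$ vanishes on a dense Zariski open subset. By Deligne [De, Corollaire 8.2.8], it is a sum of Gysin images from resolutions of the components of the complement. It too lies in $H_{<n}(X')$. Thus $a=p_*b$ lies in $H_{<n}(X)$.

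### Step 2. Degrees $i\le n-2$

This is a standard pencil argument. Choose a general pencil of hyperplane sections $Y_s$, with smooth base locus $Z$. Let $\beta:\widetilde X\to X$ be the blow-up along $Z$, so that the $Y_s$ are the fibres of $\widetilde X\to\mathbb P^1$.

For smooth $Y_s$, let $j:Z\hookrightarrow Y_s$ be the inclusion. By $B(Y_s)$, the map
$$\gamma_s=(L_{Y_s}^{\,n-1-i})^{-1}\circ j_*\circ L_Z^{\,n-2-i}:H^i(Z)\to H^i(Y_s)$$
is algebraic. Since $j_*j^*=L_{Y_s}$, it satisfies $\gamma_sj^*=\mathrm{id}$.

There are uncountably many $s$, but only countably many components of the relative Hilbert scheme. Hence cycles inducing such left inverses exist in a family over a connected finite étale cover of a dense open subset of $\mathbb P^1$. Here we use that being a left inverse of $j^*$ is a locally constant condition in a family of cycles.

Push this family forward, divide by the degree of the cover, and take its closure. We obtain a cycle $\Gamma$ on $Z\times\widetilde X$ such that, for general $s$,
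$$\Gamma_*(a|_Z)|_{Y_s}=a|_{Y_s}\qquad(a\in H^i(X)).$$

Let $e$ be the inclusion of the exceptional divisor and $\pi$ its projection to $Z$. The blow-up formula gives
$$\Gamma_*(a|_Z)=\beta^*a'+e_*\pi^*c,$$
where $c\in H^{i-2}(Z)$ and $a'=\beta_*\Gamma_*(a|_Z)\in H^i_{<n}(X)$.

By weak Lefschetz, $c=c'|_Z$ for some $c'\in H^{i-2}(X)$. Restricting to $Y_s$ gives
$$a|_{Y_s}=a'|_{Y_s}+j_*c=(a'+Lc')|_{Y_s}.$$
Weak Lefschetz again gives $a=a'+Lc'$. Induction on $i$ completes the proof of (4).

### Step 3. Inverting the Lefschetz operator

We use the positivity argument of Lieberman and Kleiman; compare Arapura [Ar]. Fix $i<n$. By (4), there is an algebraic surjection
$$\phi:V=\bigoplus_a H^{j_a}(W_a)\longrightarrow H^i(X),\qquad\dim W_a<n.$$
Give the summands the Tate twists that make $\phi$ a morphism of Hodge structures of weight $i$. Identify duals with cohomology groups by Poincaré duality.

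Conjecture $B(W_a)$ implies that the projectors onto the Lefschetz components of $H^*(W_a)$ are algebraic [Kl]. Choosing signs on these components according to the Hodge–Riemann relations gives an algebraic map
$$\tau:V^\vee\to V$$
such that $\langle x,\tau y\rangle$ polarizes $V^\vee$.

The transpose $\phi^\vee$ is algebraic and embeds $H^i(X)^\vee$ as a Hodge substructure of $V^\vee$. A polarization is nondegenerate on every Hodge substructure. Thus
$$\theta=\phi\tau\phi^\vee:H^{2n-i}(X)\longrightarrow H^i(X)$$
is an algebraic isomorphism.

Put $u=\theta L^{n-i}$. By Cayley–Hamilton, $u^{-1}$ is a polynomial in $u$ with rational coefficients, and is therefore algebraic. So is
$$(L^{n-i})^{-1}=u^{-1}\theta.$$
This proves $B(X)$ and Theorem A. ∎

## 5. Proof of Corollary B

Assume the Kimura–O'Sullivan conjecture. The even–odd decomposition of $h(X)$ gives $(S_n)$ for all $n$.

Kimura [Ki] proves that summands of finite-dimensional Chow motives are finite-dimensional, and that their homologically trivial endomorphisms are nilpotent. The part of $h_{\rm prim}(V)$ of parity opposite to $\dim V$ has zero cohomology, so it is zero. This gives $(H_n)$. By Theorem A, conjecture $B$ holds for all varieties.

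Over $\mathbb C$, conjecture $B$ implies the other standard conjectures [Kl]. This proves (1).

It also implies that André's motivated classes are algebraic. André proves that a global flat class in a smooth projective family over a connected base is motivated on every fibre if it is motivated on one. He also proves that all Hodge classes on abelian varieties are motivated [An, Théorèmes 0.5 and 0.6.2]. This gives (2) and (3).

For (4) we follow the weight argument of Bondarko and Wildeshaus. Suppose that $M\in DM_{\rm gm}(\mathbb C)$ has zero Betti realization. The spectral sequence
$$E_1^{pq}=H^q(w(M)^p)\Longrightarrow H^{p+q}(M)$$
degenerates at $E_2$ [Bo]. Hence $H(\bar wM)$ is exact. By (1) and Jannsen's theorem [Ja1], $\mathcal M_{\rm hom}$ is semisimple abelian, so $\bar wM$ is contractible.

Lift a contracting homotopy to Chow correspondences $s$. The null-homotopic chain map $ds+sd$ is homologically the identity in each degree. By Kimura's nilpotence theorem it is invertible. Thus $w(M)=0$, and therefore $M=0$.

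Finally, assume Murre's conjectures instead. They include the existence of Chow–Künneth decompositions, which gives $(S_n)$. They also imply nilpotence of homologically trivial self-correspondences [Ja2], so a Chow motive with zero cohomology is zero. A sufficiently high exterior or symmetric power of $h_{\rm prim}(V)$, according to the parity of $\dim V$, has zero cohomology. Hence $(H_n)$ holds, and (1)–(3) follow as above. ∎

## 6. Proof of Theorem C

No conjecture is assumed in this section. The proof combines Serre's analysis of component groups with the finite-test argument from Faltings's proof of the Shafarevich conjecture.

Let $r=2\dim A$, let $\rho:\Gamma_K\to\mathrm{GL}_r(\mathbb Z_3)$ be the Tate-module representation, and let $G$ be the Zariski closure of its image. Both $K(\varepsilon_A)$ and the rank are independent of $\ell$ [Se], so it suffices to use $\ell=3$.

Compute $K_3=K(A[3])$, which contains $K(\varepsilon_A)$ [SZ]. Put
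$$\Delta=\operatorname{Gal}(K_3/K),\qquad\Delta^0=\operatorname{Gal}(K_3/K(\varepsilon_A)).$$
Compute a finite set $S$ containing the primes of bad reduction and the primes above $3$. Write $P_\gamma$ for the characteristic polynomial of $\rho(\gamma)$. For $v\notin S$, the Frobenius polynomial $P_v\in\mathbb Z[x]$ is computable by counting points.

Let $\Phi_v$ be the multiplicative group generated by the roots of $P_v$. Its relations are computable in a suitable $S$-unit group of the splitting field. If $\Phi_v$ is torsion-free, Frobenius generates a Zariski-dense subgroup of a torus in $G^0$, of dimension $\operatorname{rank}\Phi_v$.

We use Serre's theorem on Frobenius tori ([Se]; see also [Zy]): *if $G$ is connected, then for a density-one set of primes, $\Phi_v$ is torsion-free of rank $\operatorname{rank}G$.*

For $f\in\mathbb Z[a_1,\dots,a_r]$, write $f(P)$ for its value on the coefficients of a monic polynomial $P$ of degree $r$.

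**Lemma 4.** *Given $f$ and a conjugacy class $c\subset\Delta$, one can decide whether $f(P_\gamma)=0$ for every $\gamma\in\Gamma_K$ above $c$.*

*Proof.* Let $d=r\deg f$. The class function $\varphi(\gamma)=1_c(\gamma)f(P_\gamma)$ is a linear function of the matrix of $\gamma$ on
$$\Lambda=\mathbb Z_3[\Delta]\otimes\bigoplus_{j=0}^d(T_3A)^{\otimes j}.$$
This lattice has a known rank $m$. The $\mathbb Z_3$-span $R$ of the image of $\Gamma_K$ in $\operatorname{End}(\Lambda)$ is an algebra of rank at most $m^2$. Thus the homomorphism $\Gamma_K\to(R/3R)^\times$ cuts out an extension of degree at most $3^{m^2}$, unramified outside $S$.

By the effective Hermite–Minkowski theorem, we can compute the compositum of all Galois extensions with these two properties. By Chebotarev, a search finds finitely many primes outside $S$ whose Frobenius classes cover its Galois group.

The conjugates of these Frobenius elements span $R/3R$, so they span $R$ by Nakayama's lemma. Therefore $\varphi$ vanishes identically exactly when it vanishes at these primes. ∎

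**Lemma 5.** *Let $c\subset\Delta$ be a conjugacy class.*

(a) *We have $c\subset\Delta^0$ if and only if some $v\notin S$ with Frobenius class $c$ has torsion-free $\Phi_v$.*

(b) *We have $c\not\subset\Delta^0$ if and only if some $f$ satisfies $f((x-1)^r)\ne0$ and $f(P_\gamma)=0$ for all $\gamma$ above $c$.*

*Proof.* (a) If $\Phi_v$ is torsion-free, Frobenius lies in $G^0$. For the converse, apply Serre's theorem and Chebotarev over $K(\varepsilon_A)$, using primes of residue degree one over $K$.

(b) If $c\subset\Delta^0$, the images of the elements above $c$ are Zariski dense in $G^0$. Since $1\in G^0$, no such $f$ exists.

Conversely, put $b=|G/G^0|$. The regular representation of $G/G^0$ is a subquotient of a finite sum $U$ of mixed tensor powers of $V_3A$. Each $g\in G\setminus G^0$ therefore has a nontrivial $b$-th root of unity as an eigenvalue on $U$. So
$$\det(1+g+\dots+g^{b-1}\mid U)$$
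vanishes on $G\setminus G^0$, while it is nonzero at the identity. It is an integral symmetric Laurent polynomial in the eigenvalues of $g$ on $V_3A$. Multiplying by a power of $\det g$ gives the required $f$. ∎

For each class $c$, search in parallel for a prime as in (a) and a polynomial as in (b), testing the latter by Lemma 4. Exactly one search terminates. This determines $\Delta^0$, and hence $K(\varepsilon_A)$.

To compute the rank, replace $K$ by $K(\varepsilon_A)$. For each $v$ with $\Phi_v$ torsion-free, the relations among the roots of $P_v$ define a subtorus $T_v\subset\mathbb G_m^r$, with $\dim T_v\le\operatorname{rank}G$. Compute equations for its image under the finite map
$$(z_i)\longmapsto\prod_i(x-z_i).$$
Use Lemma 4 to test whether every $P_\gamma$ satisfies these equations.

If the test succeeds, the characteristic polynomials of a maximal torus of $G$ lie in this image. Then $\operatorname{rank}G=\dim T_v$, and we stop. By Serre's theorem, some $T_v$ is geometrically conjugate to a maximal torus of $G$, and the test succeeds for that $v$. ∎

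## References

Citations and theorem numbers are given from memory.

- [An] Y. André, *Pour une théorie inconditionnelle des motifs*, Publ. Math. IHÉS 83 (1996).
- [Ao] K. Aoki, *The weight complex functor is symmetric monoidal*, Adv. Math. 368 (2020).
- [Ar] D. Arapura, *Motivation for Hodge cycles*, Adv. Math. 207 (2006).
- [Ay1] J. Ayoub, *Les six opérations de Grothendieck et le formalisme des cycles évanescents dans le monde motivique II*, Astérisque 315 (2007).
- [Ay2] J. Ayoub, *La réalisation étale et les opérations de Grothendieck*, Ann. Sci. ÉNS 47 (2014).
- [Ay3] J. Ayoub, *The motivic vanishing cycles and the conservation conjecture*, in *Algebraic Cycles and Motives* (2007).
- [Be] A. Beilinson, *Remarks on Grothendieck's standard conjectures*, Contemp. Math. 571 (2012).
- [Bo] M. Bondarko, *Differential graded motives*, J. Inst. Math. Jussieu 8 (2009).
- [De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
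- [GGL] A. Gallese, H. Goodson, D. Lombardo, *Monodromy groups and exceptional Hodge classes, I: Fermat Jacobians* (2024).
- [Ja1] U. Jannsen, *Motives, numerical equivalence, and semi-simplicity*, Invent. Math. 107 (1992).
- [Ja2] U. Jannsen, *Motivic sheaves and filtrations on Chow groups*, in *Motives* (1994).
- [Ki] S. Kimura, *Chow groups are finite dimensional, in some sense*, Math. Ann. 331 (2005).
- [KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I* (1973).
- [Kl] S. Kleiman, *The standard conjectures*, in *Motives* (1994).
- [Se] J.-P. Serre, *Lettres à Ken Ribet*, Œuvres IV, no. 133.
- [SZ] A. Silverberg, Yu. Zarhin, *Connectedness results for ℓ-adic representations associated to abelian varieties*, Compositio Math. 97 (1995).
- [Zy] D. Zywina, *Determining monodromy groups of abelian varieties*, Res. Number Theory 8 (2022).
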